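\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Com}{\mathbb C}
\newcommand{\Hp}{\mathbb H}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ima}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}

\title[Hydrodynamic limit of SG]{Hydrodynamic limit of the sine-Gordon equation from local thermal equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

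\begin{document}

\begin{abstract}
We prove that the sine-Gordon equation (SG) has a hydrodynamic limit on the Euler scale. Start from a local Gibbs state with any piecewise continuous temperature and topological chemical potential. Then, at all macroscopic times, the rescaled field, its potential energy and the local spectrum of its Lax operator have deterministic limits. These are given by the unique solution of the kinetic equation of generalized hydrodynamics for a gas of kinks, antikinks and breathers, whose collision kernel is the phase shift of the 2-solitons. The thermal densities of states are computed in closed form. The dynamical part of the proof is deterministic, and it also covers finite energy solutions made of a macroscopic number of solitons. We show that the transfer matrix defines in the limit a tree metric on space-time, and that a maximum principle in the spectral parameter forbids branches. B\"acklund transformations then tell kinks from antikinks.
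\end{abstract}
\maketitle

\section{Introduction and Main results}

\subsection{The model}
We study the real-valued sine-Gordon (SG) equation
\begin{equation}\label{sg}
\phi_{tt}-\phi_{xx}+\sin\phi=0,\qquad (t,x)\in\R^2 .
\end{equation}
In the variables $\xi=\frac{x+t}2$, $\eta=\frac{x-t}2$ it reads $\phi_{\xi\eta}=\sin\phi$. It conserves the topological charge $\frac1{2\pi}\int\phi_x$, and the energy and momentum, whose densities combine into
\[
\mathcal E_\pm:=\tfrac12(\phi_t\pm\phi_x)^2+1-\cos\phi .
\]
By a \emph{solution} we mean a continuous distributional solution with data $(\phi,\phi_t)(0)=(\phi_0,\omega')$, where $\phi_0$ and $\omega$ are continuous. Such solutions are unique and global. This class contains the energy space, and also thermal data, for which $\phi_t$ is a white noise.

The solitons of SG are kinks, antikinks and breathers. Mu\~noz and Palacios \cite{MP} proved that the 2-solitons are orbitally stable in the energy space, and suggested passing to three or more solitons. This article treats the regime where the number of solitons is of order $1/\ve$, in a region of length $1/\ve$, over times of order $1/\ve$. Every state of positive temperature is of this kind. The solitons overlap and never separate, so neither stability theory nor long-time asymptotics applies. The physics literature predicts a kinetic equation for their density. We derive it from \eqref{sg}.

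\subsection{Gases of kinks and breathers}
Let
\[
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad S(\vartheta)=\begin{pmatrix}\cos\vartheta&\sin\vartheta\\ \sin\vartheta&-\cos\vartheta\end{pmatrix}.
\]
Equation \eqref{sg} is the compatibility condition of the Lax pair \cite{FT}
\begin{equation}\label{lax}
\Phi_\xi=\Big(\frac{\phi_\xi}4J-\frac{i\la}2S(-\phi/2)\Big)\Phi,\qquad
\Phi_\eta=\Big(-\frac{\phi_\eta}4J+\frac{i}{2\la}S(\phi/2)\Big)\Phi .
\end{equation}
Its \emph{transfer matrix} $T(P,Q;\la)\in SL_2(\Com)$ maps $\Phi(Q)$ to $\Phi(P)$. For $\la=i\ka$, $\ka>0$, the system is real, and $\tilde\phi=4\arg\Phi$ solves the B\"acklund transformation (BT)
\begin{equation}\label{BT}
(\tilde\phi-\phi)_\xi=-2\ka\sin\frac{\tilde\phi+\phi}2,\qquad
(\tilde\phi+\phi)_\eta=-\frac2\ka\sin\frac{\tilde\phi-\phi}2 .
\end{equation}
This is the BT of \cite{MP} with parameter $-1/\ka$. We write $\tilde\phi_\ka$ for the solution that vanishes at the origin.

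On the upper half-plane $\Hp$ we set
\[
p=\frac{\ima\la}2,\quad q=\frac{\ima\la}{2|\la|^2},\quad k=\frac{p+q}2,\quad v_0=\frac{q-p}{q+p},\quad
G(\la,\la')=\log\Big|\frac{\la-\overline{\la'}}{\la-\la'}\Big| .
\]
For a measure $\nu$ we write $G\nu=\int G(\cdot,\la')\nu(d\la')$, so that $\Delta G\nu=-2\pi\nu$.

A kink or antikink corresponds to an eigenvalue $\la\in i\R_+$, and a breather to a pair $\la,-\bar\la$. The free velocity is $v_0(\la)$, and overtaking an eigenvalue $\la'$ shifts the position by $G(\la,\la')/k(\la)$. For kinks of velocities $\pm v$ this equals $2\sqrt{1-v^2}\log(1/v)$, the shift displayed by the 2-kink.

A gas is described by a density of states $\rho(t,x,d\la)$ on $\Hp$ and a signed density $\rho^c$ on $i\R_+$. Kinks and antikinks have densities $\frac12(\rho\pm\rho^c)$ on $i\R_+$, and the rest of $\rho$ counts breathers. The predicted \emph{kinetic equation} is
\begin{gather}
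\partial_t\rho+\partial_x(v\rho)=0,\qquad \partial_t\rho^c+\partial_x(v\rho^c)=0,\label{kin}\\
v(\la)=v_0(\la)+\frac1{k(\la)}\int_\Hp G(\la,\la')\big(v(\la)-v(\la')\big)\rho(d\la').\label{eos}
\end{gather}

\begin{defn}[Admissible profile]\label{def:adm}
Let $m$ be a Radon measure on $\Hp$. Let $n_0,n_0^c$ be Borel functions on $\R\times\Hp$ such that $|n^c_0|\le n_0$, $n_0^c=0$ off $i\R_+$, and $\int|n_0^c(y,\cdot)|\,dm$ is locally integrable in $y$. The profile $(\rho_0,\rho_0^c)=(n_0m,n_0^cm)$ is \emph{admissible} if
\[
\ga_0(y,\cdot):=k-G\rho_0(y)\ge0\quad\text{everywhere},
\]
and $\ga_0>0$ at $dy\otimes m$-almost every point where $n_0>0$. We denote by $N_0,N_0^c,h_0$ the primitives in $y$ of $n_0,n_0^c,\ga_0$ that vanish at $y=0$.
\end{defn}

\begin{defn}[Solutions of the kinetic equation]\label{def:sol}
A solution with data $(\rho_0,\rho_0^c)$ is given by $\rho=nm$, $\rho^c=n^cm$ and $v$, where $n,n^c,v$ are Borel functions on $\R^2\times\Hp$ with $|n^c|\le n$ and $|v|\le1$, such that:
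\begin{enumerate}
\item For $m$-a.e.\ $\la$ there is a continuous $N(\cdot,\la)\in W^{1,1}_\loc(\R^2)$ with $N_x=n$, $N_t=-vn$ and $N|_{t=0}=N_0$. There is likewise $N^c$, for $n^c$ and $N_0^c$.
\item For every $\la$ and a.e.\ $(t,x)$, we have $G\rho\le k$ and \eqref{eos} holds.
\end{enumerate}
Two solutions are identified if they have the same $N$ and $N^c$, $m$-almost everywhere.
\end{defn}

For a family $(\phi^\ve)$ of solutions of SG, with transfer matrices $T^\ve$, define
\begin{equation}\label{deps}
d^\ve(P,Q;\la):=\ve\log\|T^\ve(P/\ve,Q/\ve;\la)\| .
\end{equation}
This is a subharmonic function of $\la$. Asymptotically, $\frac1{2\pi}\Delta d^\ve(P,Q;\cdot)$ is $\ve$ times the counting measure of the eigenvalues of the Lax operator between $Q/\ve$ and $P/\ve$ (Lemma \ref{lem:zeros}).

\subsection{Main results}
Given $\bt>0$ and $\mu\in\R$, let $\psi=\psi_{\bt,\mu}$ be the positive solution of Mathieu's equation
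\begin{equation}\label{mathieu}
\tfrac1{2\bt}\psi''+(\bt\cos\phi+E)\psi=0,\qquad \psi(\phi+2\pi)=e^{2\pi\mu}\psi(\phi).
\end{equation}
It exists for exactly one real $E$, and is unique up to a factor. The Gibbs measure with formal weight $\exp(-\bt\,\text{Energy}+\mu\int\phi_x)$ is the law of the stationary process (see \cite{MV})
\begin{equation}\label{sde}
d\phi_0=\frac{\psi'(\phi_0)}{\bt\,\psi(\phi_0)}\,dx+\bt^{-1/2}dW_1,\qquad d\omega=\bt^{-1/2}dW_2 .
\end{equation}
Here $\phi_0$ is taken modulo $2\pi$, and $W_1,W_2$ are independent Brownian motions in $x$.

Now let $(\bt,\mu):\R\to(0,\infty)\times\R$ be piecewise continuous, with one-sided limits in $(0,\infty)\times\R$. \emph{Local Gibbs data} are any solution on $\R$ of \eqref{sde} with parameters $(\bt,\mu)(\ve x)$, lifted so that $\phi_0(0)\in[0,2\pi)$. Our main result is the following.

\begin{thm}[Hydrodynamic limit from local equilibrium]\label{MT1}
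Let $\phi^\ve$ be the solution of SG with local Gibbs data. Let $(\rho_0,\rho_0^c)(y)$ be the thermal densities of Theorem \ref{MT2} with parameters $(\bt,\mu)(y)$. Then \eqref{kin}--\eqref{eos} has a unique solution with these data, and the following limits hold in probability as $\ve\to0$.
\begin{enumerate}
\item[(L1)] \emph{Spectrum.} For all $t\in\R$ and $x<x'$, vaguely on $\Hp$,
\[
\tfrac1{2\pi}\Delta d^\ve\big((t,x),(t,x');\cdot\big)\longrightarrow\big(N(t,x',\cdot)-N(t,x,\cdot)\big)m=\int_x^{x'}\rho(t,s)\,ds .
\]
\item[(L2)] \emph{Potential energy.} Weakly-$*$ in $L^\infty(\R^2)$,
\[
1-\cos\phi^\ve(t/\ve,x/\ve)\rightharpoonup V:=8\int_\Hp p\,(1+v)\,d\rho=8\int_\Hp q\,(1-v)\,d\rho .
\]
\item[(L3)] \emph{Field.} For all $(t,x)\in\R^2$,
\[
\ve\,\phi^\ve(t/\ve,x/\ve)\longrightarrow2\pi\int_{i\R_+}N^c(t,x,\la)\,m(d\la).
\]
\end{enumerate}
\end{thm}

\begin{rem}
There is no restriction on the temperature, the density or the macroscopic time. If $(\bt,\mu)$ is constant on each half-line (the partitioning protocol), uniqueness shows that $\rho$, $\rho^c$ and $V$ depend only on $x/t$.
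\end{rem}

The initial densities are explicit. For $\la=|\la|e^{i\al}$ with $0<\al\le\frac\pi2$, put
\[
w=\psi(2\chi-2a)\,\psi(-2\chi-2a),\qquad b=4\sqrt{(\sin^2\al-\sin^2a)(|\la|^2+|\la|^{-2}+2\cos2\chi)} .
\]
Let $\iint$ denote the integral over $0\le\chi\le2\pi$, $|a|\le\al$, and let $I_0,I_1$ be the modified Bessel functions. With $Z(\la)=\iint w\,I_0(\bt b)$, define
\begin{equation}\label{gamma}
\ga_{\bt,\mu}(\la)=\frac1{16Z(\la)}\iint w\,b\,I_1(\bt b),\qquad
\tilde c(\ka)=\frac{2(\ka^2-\ka^{-2})}{Z(i\ka)}\iint w\,\sin2a\,\frac{I_1(\bt b)}b .
\end{equation}
The second integral is taken at $\la=i\ka$. We extend $\ga_{\bt,\mu}$ to $\Hp$ by $\ga_{\bt,\mu}(-\bar\la)=\ga_{\bt,\mu}(\la)$.

\begin{thm}[Thermal densities of states]\label{MT2}
The function $\ga_{\bt,\mu}$ is the Lyapunov exponent of the Lax operator under the Gibbs measure. It is positive, and equals $k-G\rho_{\bt,\mu}$ with $\rho_{\bt,\mu}=\frac1{2\pi}\Delta\ga_{\bt,\mu}\ge0$. This measure has a smooth density off $i\R_+$, and a smooth integrable density with respect to length on $i\R_+$. The density of charge is $\rho^c_{\bt,\mu}=-\frac1{4\pi}\tilde c'(\ka)\,d\ka$, and $|\rho^c_{\bt,\mu}|\le\rho_{\bt,\mu}$.
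\end{thm}

Let us place these results in context. For data decaying at infinity, the stability and asymptotics of SG solitons are studied in \cite{MP,AMP,CLL,CL}. The kinetic equation goes back to Zakharov \cite{Zak} for dilute gases, and to El and El--Kamchatnov \cite{El,EK} for dense ones. It reappeared as generalized hydrodynamics in \cite{CDY,BCDF}.

For classical SG, Koch and Bastianello \cite{KB} obtained the thermodynamics and the hydrodynamic equations as a formal semiclassical limit of the quantum model, and tested them numerically. They found that radiation is accounted for by light breathers, and they left a purely classical treatment open. Theorems \ref{MT1} and \ref{MT2} give one, and indeed no separate radiative species appears. We have not compared \eqref{gamma} with their integral equations.

Rigorous hydrodynamic limits of this type are known for hard rods \cite{BDS}, for the box-ball system \cite{CS}, and, by recent work of Aggarwal and Nicoletti \cite{AN}, for the Toda lattice. For KdV and modified KdV gases, see \cite{Doy,GGJMM}. We know of no earlier proof for SG. Compared with Toda, the Lax operator is not self-adjoint, its spectrum fills a half-plane, the thermal energy density is infinite, and the spectrum alone does not determine the charge.

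\medskip

Randomness is used only at $t=0$. The dynamical statement behind Theorem \ref{MT1} is deterministic. Write $Q_y=(0,y)$.

\begin{thm}[Propagation of spectral profiles]\label{MT3}
Let $(\rho_0,\rho_0^c)$ be admissible, and let $(\phi^\ve)$ be any family of solutions of SG such that, for all $y<y'$,
\begin{equation}\label{H1}
d^\ve(Q_y,Q_{y'};\cdot)\longrightarrow h_0(y',\cdot)-h_0(y,\cdot)\quad\text{in }L^1_\loc(\Hp).
\end{equation}
Then \eqref{kin}--\eqref{eos} has a unique solution, and {\rm(L1)} and {\rm(L2)} hold. Assume in addition that, for all $y\in\R$ and $\ka>0$,
\begin{equation}\label{H2}
\begin{aligned}
\ve\phi^\ve(0,y/\ve)&\longrightarrow\Lambda_0(y):=2\pi\int N_0^c(y,\la)\,m(d\la),\\
\ve\tilde\phi^\ve_\ka(0,y/\ve)&\longrightarrow\tilde\Lambda_0(y,\ka):=2\pi\int\sgn(|\la|-\ka)\,N_0^c(y,\la)\,m(d\la).
\end{aligned}
\end{equation}
Then {\rm(L3)} holds too.
\end{thm}

The second line of \eqref{H2} says that the BT reverses the charge of the kinks with eigenvalue below $i\ka$. Two consequences concern the energy space.

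\begin{cor}[Energy and momentum]\label{MT4}
Assume \eqref{H1}. Suppose that the $\phi^\ve$ have locally finite energy, and that $\mathcal E^\ve_\pm(t/\ve,\cdot/\ve)$ converge in distributions at $t=0$. Then they converge for every $t$, and the limits solve $(\partial_t\mp\partial_x)\mathcal E_\pm=\mp2\partial_xV$. If the identities $\mathcal E_+=16\int p\,d\rho$ and $\mathcal E_-=16\int q\,d\rho$ hold at $t=0$, they hold at all times.
\end{cor}

Fix $L>0$. A \emph{cell} is a pair $(f,g)\in H^1(0,L)\times L^2(0,L)$ with $f(0)=0$ and $f(L)\in2\pi\Z$. Examples are the vacuum $(0,0)$ and truncated kinks, breathers or 2-solitons.

\begin{cor}[Random soliton trains]\label{MT5}
Take a finite set of cells containing the vacuum and at least one other cell. Split $\R$ into finitely many intervals, and assign to each one a probability that charges every cell. On each $[jL,(j+1)L]$ place an independent cell, drawn with the probability assigned to the point $\ve jL$, and add multiples of $2\pi$ to make $\phi_0$ continuous with $\phi_0(0)=0$. Then {\rm(L1)--(L3)} hold in probability, for the solution of \eqref{kin}--\eqref{eos} with a deterministic admissible profile.
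\end{cor}

Cutting off these data for $|x|>R/\ve$ gives finite energy solutions, for which the same limits hold in the region $|x|+|t|<R$.

\begin{rem}
We prove neither a rate of convergence nor convergence of the microscopic statistics to a generalized Gibbs measure. Definition \ref{def:adm} excludes condensates, for which $\ga_0$ vanishes on the spectrum.
\end{rem}

We now describe the proof. For fixed $\la$, the function $\log\|T\|$ is a distance pulled back from hyperbolic space, so any limit $d$ of $d^\ve$ is a tree metric on space-time. This is the degeneration of Morgan and Shalen \cite{MS}. For fixed points, $d$ is subharmonic in $\la$, as Lyapunov exponents are \cite{CrS}. By \eqref{H1}, the initial line is a geodesic of the tree.

The main step is Proposition \ref{prop:branch}: the distance from a later point to this geodesic is again subharmonic in $\la$, and the light cone forces it to vanish. So the tree is a line, with a coordinate $h(t,x,\la)$ that solves a monotone elliptic problem in $\la$. This problem is a form of the height-field equation of \cite{DSY,HD}. The contraction argument of \cite{HD} does not cover the present setting, and we use the maximum principle instead.

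For Theorem \ref{MT2} we exhibit the stationary law of the projectivized Lax equation. Its form is suggested by the double BT and by the B\"acklund kernels of Pasquier and Gaudin \cite{PG}.

\subsection*{Organization of this article}
Section \ref{s2} collects preliminaries. Section \ref{s3} reduces the kinetic equation to an elliptic problem, and Section \ref{s4} identifies the limit of $d^\ve$. Section \ref{s5} treats the potential energy and the charge, and completes the proof of Theorem \ref{MT3}. Section \ref{s6} proves Theorem \ref{MT2}, and Section \ref{s7} proves Theorem \ref{MT1} and the corollaries. One computation is left to Appendix \ref{app}.

\section{Preliminaries}\label{s2}

\subsection{The transfer matrix}
Put $\phi_\pm=\frac12(\phi_0\pm\omega)$ and $z=\phi-\phi_+(x+t)-\phi_-(x-t)$. Then SG becomes $z_{\xi\eta}=\sin\phi$ with zero Cauchy data. Picard iteration gives a unique global solution $z\in C^1$. It depends continuously in $C^1_\loc$ on $(\phi_0,\omega)\in C^0_\loc$.

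The substitution $\Phi=e^{(\phi_+-\phi_-)J/4}\Theta$ replaces $\phi_\xi,\phi_\eta$ in \eqref{lax} by $z_\xi,z_\eta$, and conjugates the matrices $S$ by a rotation. The new system has continuous coefficients, and gives \eqref{lax} its meaning. It is compatible for smooth data, because $[J,S]=2S'$ and $[S(\vartheta),S(\vartheta')]=2\sin(\vartheta-\vartheta')J$. By approximation it is compatible for all data. Thus $T$ is well defined and holomorphic in $\la\ne0$, with
\[
T(-\bar\la)=\overline{T(\la)},\qquad T(\bar\la)^*=T(\la)^{-1}.
\]

Let $\Phi\ne0$ be a vector or matrix solution, with Euclidean norm $|\Phi|$. Write $e_\vartheta=(\cos\vartheta,\sin\vartheta)$. Then $\langle\Phi,S(\vartheta)\Phi\rangle=|\Phi|^2\,\mathbf n\cdot e_\vartheta$ for some $\mathbf n\in\R^2$ with $|\mathbf n|\le1$, and \eqref{lax} gives
\begin{equation}\label{growth}
\partial_\xi\log|\Phi|=pf_1,\qquad \partial_\eta\log|\Phi|=qf_2,\qquad f_1=\mathbf n\cdot e_{-\phi/2},\quad f_2=\mathbf n\cdot e_{\phi/2}.
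\end{equation}
Since $\|T^{-1}\|=\|T\|$ in $SL_2$, each $d^\ve(\cdot,\cdot;\la)$ is a pseudo-metric. By \eqref{growth},
\begin{equation}\label{lip}
d^\ve(P,P';\la)\le p\,|\xi-\xi'|+q\,|\eta-\eta'| .
\end{equation}

Two real solutions of \eqref{lax} are either everywhere or nowhere parallel. Hence the increments of two solutions of \eqref{BT} between two given points differ by at most $4\pi$.

\subsection{Potential theory}
A function on $\Hp$ is \emph{$\delta$-subharmonic} if it is the difference of two locally bounded subharmonic functions. We use the following classical facts.

\begin{enumerate}
\item[(P1)] A locally bounded sequence of subharmonic functions has a subsequence that converges in $L^1_\loc$ to a subharmonic function. A $\delta$-subharmonic function is, at every point, the limit of its means over small discs. So inequalities between such functions that hold a.e.\ hold everywhere. Their Laplacians have no atoms. See \cite{AG}.

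\item[(P2)] If $u$ is $\delta$-subharmonic, so is $u^+$. The measure $\Delta u^+$ equals $\Delta u$ on $\{u>0\}$, vanishes on $\{u<0\}$, and is nonnegative on $\{u=0\}$. This is Kato's inequality together with the locality of $\Delta$ in the fine topology; see \cite{BeT} or \cite[Chapter 3]{GZ}.

\item[(P3)] If $u$ is subharmonic and $u\le C\min(p,q)$, then $u\le0$. Indeed, $\min(p,q)$ tends to zero at $\R\cup\{\infty\}$.

\item[(P4)] If $u$ is superharmonic and $0\le u\le C(p+q)$, then $u=G\nu+c_1p+c_2q$ with $\nu=-\frac1{2\pi}\Delta u$ and $c_1,c_2\ge0$. A harmonic function bounded above by a potential $G\nu\not\equiv\infty$ is nonpositive. These follow from the theorems of Riesz and Herglotz \cite{AG}.
\end{enumerate}

The eigenvalues of the Lax operator with boundary conditions $\Phi(Q)\parallel\mathbf b$ and $\Phi(P)\perp\mathbf a$ are the zeros of $\mathbf a\cdot T(P,Q;\la)\mathbf b$.

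\begin{lem}[Counting eigenvalues]\label{lem:zeros}
Suppose $d^\ve(P,Q;\cdot)\to d$ in $L^1_\loc$. Let $\mathbf a,\mathbf b$ be independent uniform unit vectors of $\R^2$. Then $\ve$ times the counting measure of the zeros of $\mathbf a\cdot T^\ve(P/\ve,Q/\ve;\cdot)\mathbf b$ converges vaguely to $\frac1{2\pi}\Delta d$, in probability.
\end{lem}

\begin{proof}
For $\mathbf z\in\Com^2$ we have $\mathbb E\log|\mathbf a\cdot\mathbf z|\ge\log|\mathbf z|-C$. Applying this twice, the nonnegative quantity $\log\|T\|-\log|\mathbf a\cdot T\mathbf b|$ has expectation bounded by an absolute constant. So $\ve\log|\mathbf a\cdot T^\ve\mathbf b|\to d$ in $L^1_\loc$, in probability. Now take Laplacians.
\end{proof}

\section{The kinetic equation}\label{s3}

Fix an admissible profile. We often omit the variable $\la$. For $y<y'$, the function
\begin{equation}\label{h0}
h_0(y')-h_0(y)=k\,(y'-y)-G\big[(N_0(y')-N_0(y))m\big]
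\end{equation}
is nonnegative and subharmonic. In particular $\Delta h_0(y)=2\pi N_0(y)m$.

For $m$-a.e.\ $\la$, the function $n_0(\cdot,\la)$ is locally integrable and vanishes a.e.\ on $\{\ga_0=0\}$. For such $\la$ we have $dN_0=(n_0/\ga_0)\,dh_0$. A change of variables then gives locally absolutely continuous functions $F,F^c$, defined on the range of $h_0(\cdot,\la)$, such that
\begin{equation}\label{F}
N_0(y,\la)=F(h_0(y,\la),\la),\qquad N_0^c(y,\la)=F^c(h_0(y,\la),\la),\qquad |(F^c)'|\le F'.
\end{equation}

\begin{defn}
Let $P=(t,x)$. A $\delta$-subharmonic function $u$ \emph{solves $(E_P)$} if $h_0(x-|t|)\le u\le h_0(x+|t|)$ and
\[
\Delta u=2\pi F(u,\cdot)\,m,\qquad |u-h_0(x+t)|\le|t|\,q,\qquad |u-h_0(x-t)|\le|t|\,p .
\]
\end{defn}

We write $P\le P'$ when $\xi\le\xi'$ and $\eta\le\eta'$.

\begin{lem}[Comparison]\label{lem:comp}
If $P\le P'$, $u$ solves $(E_P)$ and $u'$ solves $(E_{P'})$, then $u\le u'$. In particular $(E_P)$ has at most one solution.
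\end{lem}

\begin{proof}
Since $F$ is nondecreasing, $\Delta(u-u')\ge0$ on $\{u>u'\}$. By (P2), $(u-u')^+$ is subharmonic. Since $h_0$ is nondecreasing, $u-u'\le(|t|+|t'|)\min(p,q)$. We conclude by (P3).
\end{proof}

\begin{prop}[Uniqueness]\label{prop:uniq}
Given a solution of the kinetic equation, let
\begin{equation}\label{h}
h(P,\cdot):=k\,(x-v_0t)-G[N(P,\cdot)m].
\end{equation}
Then $h(P,\cdot)$ solves $(E_P)$, and $N=F(h)$, $N^c=F^c(h)$. Hence there is at most one solution.
\end{prop}

\begin{proof}
Let $y_\pm=x\pm|t|$. Since $N_\xi=(1-v)n$ and $N_\eta=(1+v)n$ are nonnegative, $N_0(y_-)\le N(P)\le N_0(y_+)$. So $h$ is finite, $\delta$-subharmonic in $\la$, continuous in $P$, and equal to $h_0$ at $t=0$. Its distributional derivatives are $h_x=k-G\rho\ge0$ and $h_t=-kv_0+G(v\rho)$. Equation \eqref{eos} says exactly that $h_t=-vh_x$. Therefore
\begin{equation}\label{hder}
0\le h_\xi=p-G[(1-v)\rho]\le p,\qquad 0\le h_\eta=q-G[(1+v)\rho]\le q .
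\end{equation}
This gives the inequalities in $(E_P)$. As $\Delta h(P)=2\pi N(P)m$, it remains to prove $N=F(h)$ and $N^c=F^c(h)$.

Fix $\la$ outside an $m$-null set. We have $dh\wedge dN=0$ a.e.\ in $\R^2$. Hence $\oint g(h)\,dN=0$ around the triangle $Q_{y_-}PQ_{y_+}$, for every smooth $g$. To justify this, mollify $N$, apply Stokes' formula, and pass to the limit after writing the boundary term as $-\oint N\,d(g(h))$.

The boundary of the triangle consists of two paths from $Q_{y_-}$ to $Q_{y_+}$, and $h$ and $N$ are nondecreasing along both. We have shown that the image of $dN$ under $h$ is the same measure for the two paths. For the base this image is $dF$, which has no atoms. Thus $N(P)-N_0(y_-)=F(h(P))-F(h_0(y_-))$, that is, $N=F(h)$. The same argument applies to $N+N^c$.
\end{proof}

\begin{prop}[Converse]\label{prop:conv}
Suppose that $(E_P)$ has a solution $h(P,\cdot)$ for every $P$, and that $|h(P)-h(P')|\le p|\xi-\xi'|+q|\eta-\eta'|$. Then $N=F(h)$ and $N^c=F^c(h)$ define a solution of the kinetic equation, and \eqref{h} holds.
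\end{prop}

\begin{proof}
By Lemma \ref{lem:comp}, $h$ is nondecreasing in $\xi$ and $\eta$. Let $P\le P'$ have the same $\eta$, and put $\ell=\xi'-\xi$. The function $u=p\ell-h(P')+h(P)$ is superharmonic, and $0\le u\le p\ell$. By (P4),
\[
u=G\big[(N(P')-N(P))m\big]+cp,\qquad c\ge0 .
\]
On the other hand, $(E_P)$, $(E_{P'})$ and \eqref{h0} give $u\le G[(N_0(2\xi')-N_0(2\xi))m]+Cq$. So the harmonic function $cp-Cq$ lies below a potential, and (P4) gives $c=0$. The same argument works in the direction $\eta$. Since $h$ and $N$ vanish at the origin, \eqref{h} follows.

On null lines and horizontal lines $h$ is monotone and Lipschitz, so $N$ and $N^c$ are absolutely continuous there. In particular they belong to $W^{1,1}_\loc$, with $\nabla N=F'(h)\nabla h$ and $\nabla N^c=(F^c)'(h)\nabla h$. Choose Borel versions of the derivatives with $h_\xi,h_\eta\ge0$, and set
\[
v=-h_t/h_x\ \ (v=0\text{ if }h_x=0),\qquad n=F'(h)h_x,\qquad n^c=(F^c)'(h)h_x .
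\]
Then $|v|\le1$, $|n^c|\le n$, and item (1) of Definition \ref{def:sol} holds. Differentiating \eqref{h} along null lines with Tonelli's theorem gives $h_x=k-G\rho$ and $h_t=-kv_0+G(v\rho)$, for each $\la$ and a.e.\ $P$. So $G\rho\le k$, and $h_t+vh_x=0$ is \eqref{eos}.
\end{proof}

\section{The limit of the transfer matrix}\label{s4}

In this section we assume \eqref{H1}.

\begin{lem}[Limit trees]\label{lem:tree}
Every sequence $\ve\to0$ has a subsequence along which $d^\ve(P,Q;\cdot)\to d(P,Q;\cdot)$ in $L^1_\loc$, for all $P,Q$. The limit is subharmonic in $\la$. For every $\la$ it is a pseudo-metric that satisfies \eqref{lip}, $d(Q_y,Q_{y'})=|h_0(y)-h_0(y')|$, and
\begin{equation}\label{four}
d_{12}+d_{34}\le\max(d_{13}+d_{24},\,d_{14}+d_{23}),\qquad d_{ij}=d(P_i,P_j),
\end{equation}
for any four points $P_1,\dots,P_4$.
\end{lem}

\begin{proof}
Use (P1) on a countable dense set of pairs $(P,Q)$, and then \eqref{lip}. For \eqref{four}, write $T_{ij}=T(P_i,P_j)=\Psi_i\Psi_j^{-1}$ with $\Psi_i\in SL_2(\Com)$. Up to sign, the entries of $T_{ij}$ are the determinants $[\mathbf a,\mathbf b]$ formed by a row of $\Psi_i$ and a row of $\Psi_j$. Pl\"ucker's identity
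\[
[\mathbf a,\mathbf b][\mathbf c,\mathbf d]=[\mathbf a,\mathbf c][\mathbf b,\mathbf d]-[\mathbf a,\mathbf d][\mathbf b,\mathbf c]
\]
therefore gives $\|T_{12}\|\|T_{34}\|\le8\max(\|T_{13}\|\|T_{24}\|,\|T_{14}\|\|T_{23}\|)$. Take $\ve\log$ and pass to the limit. All the relations hold for a.e.\ $\la$, hence for every $\la$ by (P1).
\end{proof}

Fix $P=(t,x)$ and an interval $[y_-,y_+]\supset[x-|t|,x+|t|]$. Write $d_y=d(P,Q_y)$, and define $\delta$-subharmonic functions $e$ and $u$ by
\begin{equation}\label{eu}
d_{y_-}=e+u-h_0(y_-),\qquad d_{y_+}=e+h_0(y_+)-u .
\end{equation}
The triangle inequality gives $e\ge0$ and $h_0(y_-)\le u\le h_0(y_+)$. In the tree, $u$ is the projection of $P$ on the initial segment, and $e$ is the distance to it.

\begin{lem}\label{lem:proj}
For $y\in[y_-,y_+]$ we have $d_y=e+|u-h_0(y)|$. Moreover $e\le|t|\min(p,q)$.
\end{lem}

\begin{proof}
Apply \eqref{four} to $P,Q_y,Q_{y_-},Q_{y_+}$. After subtracting $h_0(y_+)-h_0(y_-)$, it reads
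\[
d_y\le\max\big(d_{y_-}-h_0(y)+h_0(y_-),\ d_{y_+}-h_0(y_+)+h_0(y)\big)=e+|u-h_0(y)| .
\]
The reverse inequality is the triangle inequality. Finally, \eqref{lip} gives $d_{x+t}\le|t|q$ and $d_{x-t}\le|t|p$.
\end{proof}

\begin{prop}[Absence of branches]\label{prop:branch}
We have $e\equiv0$ and $\Delta u=2\pi F(u,\cdot)m$.
\end{prop}

\begin{proof}
Each $d_y$ is subharmonic. By Lemma \ref{lem:proj} and (P2), for $y\in[y_-,y_+]$,
\begin{align}
\Delta e+\Delta u-2\pi N_0(y)m&\ge0\quad\text{on }\{u>h_0(y)\},\label{i1}\\
\Delta e-\Delta u+2\pi N_0(y)m&\ge0\quad\text{on }\{u<h_0(y)\}.\label{i2}
\end{align}
By \eqref{eu}, inequality \eqref{i1} holds on all of $\Hp$ when $y=y_-$, and so does \eqref{i2} when $y=y_+$.

Let $\dot e,\dot u,\dot m$ be the densities of $\Delta e,\Delta u,2\pi m$ with respect to $\hat m=m+|\Delta e|+|\Delta u|$. Outside one $\hat m$-null set, the corresponding inequalities between densities hold for $y=y_\pm$ and for all rational $y\in[y_-,y_+]$. Fix $\la$ outside this set, and let
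\[
[Y_-,Y_+]=\{y\in[y_-,y_+]:\ h_0(y,\la)=u(\la)\}.
\]
This interval is not empty. Let $y\uparrow Y_-$ in \eqref{i1}, or take $y=y_-$ if $Y_-=y_-$. Treat \eqref{i2} in the same way at $Y_+$. By \eqref{F}, $N_0$ is continuous in $y$ and $N_0(Y_\pm,\la)=F(u(\la),\la)$ for $m$-a.e.\ $\la$. We obtain
\begin{equation}\label{key}
\dot e\ge\big|\dot u-F(u,\cdot)\,\dot m\big|\qquad\hat m\text{-a.e.}
\end{equation}
In particular $e$ is subharmonic. Lemma \ref{lem:proj} and (P3) give $e\equiv0$. Then \eqref{key} is the equation for $u$.
\end{proof}

\begin{cor}\label{cor:conv}
The kinetic equation has a unique solution. With $h$ given by \eqref{h}, the whole family satisfies $d^\ve(P,P';\cdot)\to|h(P)-h(P')|$ in $L^1_\loc$, for all $P,P'$. In particular {\rm(L1)} holds.
\end{cor}

\begin{proof}
We now know that $d(P,Q_y)=|u-h_0(y)|$ on $[y_-,y_+]$. So, for each $\la$, the point $P$ is at distance zero from some $Q_Y$ with $h_0(Y)=u$ and $|Y-x|\le|t|$. It follows that $u=:h(P)$ does not depend on the interval, and that $d(P,P')=|h(P)-h(P')|$.

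By \eqref{lip} and Proposition \ref{prop:branch}, $h(P)$ solves $(E_P)$ and Proposition \ref{prop:conv} applies. Proposition \ref{prop:uniq} gives uniqueness, so the limit does not depend on the subsequence. Since $h$ is nondecreasing in $x$, taking Laplacians gives (L1).
\end{proof}

\section{Potential energy and charge. Proof of Theorem \ref{MT3}}\label{s5}

\subsection{Proof of (L2)}
Let $\Omega\subset\R^2$ be a bounded open set, and fix $y$ with $y<x-|t|$ on $\Omega$. Apply \eqref{growth} to the matrix solution $\Phi^\ve=T^\ve(\cdot,Q_y/\ve;\la)$. By Corollary \ref{cor:conv},
\[
\ve\log|\Phi^\ve(P/\ve)|\to h(P)-h_0(y)\quad\text{in }L^1_\loc(\Omega\times\Hp).
\]
So, by \eqref{hder}, the rescaled functions $f_1^\ve,f_2^\ve$ satisfy
\[
1-f_1^\ve\rightharpoonup\frac{G[(1-v)\rho]}p,\qquad 1-f_2^\ve\rightharpoonup\frac{G[(1+v)\rho]}q
\]
weakly-$*$ in $L^\infty(\Omega\times\Hp)$. Since $\cos\phi=e_{-\phi/2}\cdot e_{\phi/2}$, we have for every $\delta>0$
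\[
|f_2-\cos\phi|\le|\mathbf n-e_{-\phi/2}|\le\sqrt{2(1-f_1)}\le\delta+\frac{1-f_1}{2\delta}.
\]
Hence any weak-$*$ limit $\bar V$ of $1-\cos\phi^\ve(P/\ve)$ satisfies, for a.e.\ $(P,\la)$,
\begin{equation}\label{Vineq}
\Big|\bar V-\frac{G[(1+v)\rho]}q\Big|\le\delta+\frac{G[(1-v)\rho]}{2\delta p}.
\end{equation}

Let $\langle\cdot\rangle_R$ be the mean over $\la=Re^{i\al}$ with weight $\frac2\pi\sin^2\al\,d\al$. The Fourier series of $G$ gives
\[
\frac1\pi\int_0^\pi G(Re^{i\al},\la)\sin\al\,d\al=\ima\la\cdot\min\Big(\frac1R,\frac R{|\la|^2}\Big).
\]
Therefore, for any positive measure $\nu$,
\[
\Big\langle\frac{G\nu}q\Big\rangle_R=8\int p\,\min\Big(1,\frac{R^2}{|\la|^2}\Big)d\nu,\qquad
\Big\langle\frac{G\nu}p\Big\rangle_R=8\int q\,\min\Big(1,\frac{|\la|^2}{R^2}\Big)d\nu .
\]
Average \eqref{Vineq} and let $R\to\infty$, avoiding a null set of radii. The last term tends to zero by dominated convergence, because $G[(1-v)\rho]\le p$. Monotone convergence on the left, followed by $\delta\to0$, gives $\bar V=8\int p(1+v)\,d\rho$. Exchanging the roles of $f_1$ and $f_2$ and letting $R\to0$ gives $\bar V=8\int q(1-v)\,d\rho$. \qed

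\subsection{B\"acklund transformations and the charge}
We identify $\ka>0$ with $i\ka\in\Hp$.

\begin{lem}\label{lem:var}
Suppose $d^\ve(P,Q;\cdot)\to d$ in $L^1_\loc$. Suppose also that $\ve\big(\tilde\phi^\ve_\ka(P/\ve)-\tilde\phi^\ve_\ka(Q/\ve)\big)\to g(\ka)$ for $\ka$ in a dense set. Then $g$ extends to a continuous function of locally bounded variation, and $|dg|\le2\Delta d$ as measures on $i\R_+$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:zeros} we can choose real unit vectors $\mathbf a^\ve,\mathbf b^\ve$ for which the rescaled zero counting measures converge to $\frac1{2\pi}\Delta d$. Let $\vartheta^\ve(\ka)$ be the increment of the argument of $T^\ve(\cdot,Q/\ve;i\ka)\mathbf b^\ve$ from $Q/\ve$ to $P/\ve$. It is continuous in $\ka$, and $4\vartheta^\ve$ differs from the increment of $\tilde\phi^\ve_\ka$ by at most $4\pi$.

On an interval of $\ka$ that contains no zero of $\mathbf a^\ve\cdot T^\ve\mathbf b^\ve$, the angle $\vartheta^\ve$ changes by less than $\pi$. Thus $|\vartheta^\ve(\ka')-\vartheta^\ve(\ka)|\le\pi(\#+1)$, where $\#$ is the number of zeros in $i[\ka,\ka']$. In the limit, $|g(\ka')-g(\ka)|\le2\Delta d\,(i[\ka,\ka'])$. The lemma follows because $\Delta d$ has no atoms.
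\end{proof}

\subsection{Proof of (L3)}
Fix $P=(t,x)$ and let $y_\pm=x\pm|t|$. We use \eqref{H2} only for rational $\ka$, and for $y$ rational or equal to $y_\pm$.

By \eqref{BT}, the function $\ve(\tilde\phi^\ve_\ka+\phi^\ve)$ changes by at most $2|t|/\ka$ between $Q_{x+t}/\ve$ and $P/\ve$. Likewise, $\ve(\tilde\phi^\ve_\ka-\phi^\ve)$ changes by at most $2\ka|t|$ between $Q_{x-t}/\ve$ and $P/\ve$. So along a subsequence $\ve\phi^\ve(P/\ve)\to\Lambda$ and $\ve\tilde\phi^\ve_\ka(P/\ve)\to\tilde\Lambda(\ka)$ for all rational $\ka$. By \eqref{H2}, $\tilde\Lambda_0+\Lambda_0\to0$ as $\ka\to\infty$, and $\tilde\Lambda_0-\Lambda_0\to0$ as $\ka\to0$. The two bounds above then give
\begin{equation}\label{ends}
\tilde\Lambda(\infty)=-\Lambda,\qquad\tilde\Lambda(0^+)=\Lambda .
\end{equation}

Apply Lemma \ref{lem:var} to $P$ and $Q_y$. Since $d_\ka\tilde\Lambda_0(y,\cdot)=-4\pi N_0^c(y)m$, we get
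\[
\big|d\tilde\Lambda+4\pi N_0^c(y)m\big|\le2\Delta|h(P)-h_0(y)|\quad\text{on }i\R_+ .
\]
By (P2), the right side equals $4\pi|N(P)-N_0(y)|m$ on the set $\{h(P)>h_0(y)\}$. When $y=y_-$, this equality holds everywhere.

Now argue as in Proposition \ref{prop:branch}. Take densities with respect to $m+|d\tilde\Lambda|$, fix a typical $\la\in i\R_+$, and let $y\uparrow Y_-$ through the rationals, or take $y=y_-$ if $Y_-=y_-$. Then $N_0(y)\to N(P)$ and $N_0^c(y)\to F^c(h(P))=N^c(P)$. Hence
\[
d\tilde\Lambda=-4\pi N^c(P)\,m .
\]
The function $N^c(P,\cdot)$ is $m$-integrable by Definition \ref{def:adm}. Integrating over $i\R_+$ and using \eqref{ends}, we find $\Lambda=2\pi\int N^c(P)\,dm$. This proves (L3), and completes the proof of Theorem \ref{MT3}. \qed

\section{Thermal states. Proof of Theorem \ref{MT2}}\label{s6}

\subsection{A diffusion on the sphere}
On the line $t=0$, the Lax pair is the Stratonovich equation
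\begin{equation}\label{laxx}
d\Phi=\tfrac14J\Phi\circ d\omega+\Big(-\frac{i\la}4S(-\phi/2)+\frac i{4\la}S(\phi/2)\Big)\Phi\,dx .
\end{equation}
By symmetry we take $\re\la\ge0$, and we put $\tau=\re\la/\ima\la=\cot\al$. We use coordinates $(s,\theta)$ on the sphere $\Com P^1$, defined for unit vectors by
\[
s=\langle\Phi,-iJ\Phi\rangle,\qquad r=\sqrt{1-s^2},\qquad\langle\Phi,S(\vartheta)\Phi\rangle=r\cos(\theta-\vartheta).
\]
Then $f_1=r\cos(\theta+\frac\phi2)$ and $f_2=r\cos(\theta-\frac\phi2)$. Put
\[
A=pf_1+qf_2,\qquad B=pf_1-qf_2 .
\]
By \eqref{growth}, $\partial_x\log|\Phi|=A/2$.

The noise in \eqref{laxx} adds $d\omega/2$ to $d\theta$. The real parts of the two coefficients in the drift produce the gradient of $A$, and their imaginary parts produce the Hamiltonian field of $\tau B$. So the drift is the vector field
\begin{equation}\label{X}
X=(-sA+\tau B_\theta)\,\partial_s+r^{-2}(A_\theta+\tau sB)\,\partial_\theta,
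\end{equation}
whose divergence with respect to $ds\,d\theta$ is $-2A$. For constant $(\bt,\mu)$, the pair $(\phi,[\Phi])$ is a diffusion on $(\R/4\pi\Z)\times\Com P^1$ with generator
\[
\mathcal L=\mathcal L_0+\frac{\psi'}{\bt\psi}\partial_\phi,\qquad\mathcal L_0=\frac1{2\bt}\partial_\phi^2+\frac1{8\bt}\partial_\theta^2+X .
\]

\begin{prop}[The stationary law]\label{prop:stat}
Let $\tau>0$, and set
\[
a=\arctan\frac s\tau,\qquad M=\frac{8\tau(\tau A+sB_\theta)}{\tau^2+s^2}.
\]
The unique invariant probability of $\mathcal L$ is
\[
\Pi_\la=C\,\psi(\phi)\,\psi(-\phi-4a)\,\frac{e^{\bt M}}{\tau^2+s^2}\,d\phi\,ds\,d\theta .
\]
\end{prop}

\begin{proof}
The density is smooth and positive, and it is periodic in $\phi$ by \eqref{mathieu}. Also by \eqref{mathieu}, $\mathcal Lg=\psi^{-1}(\mathcal L_0+\bt\cos\phi+E)(\psi g)$. Put $K=e^{\bt M}/(\tau^2+s^2)$. Invariance amounts to
\begin{equation}\label{adj}
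(\mathcal L_0^*+\bt\cos\phi+E)\big(K\,\psi(-\phi-4a)\big)=0 .
\end{equation}
Appendix \ref{app} proves the three identities
\begin{gather}
M_\phi=4Xa,\label{I1}\\
\tfrac12M_{\phi\phi}+\tfrac18M_{\theta\theta}=\operatorname{div}X-\frac{2s\,Xs}{\tau^2+s^2},\label{I2}\\
XM=\tfrac12M_\phi^2+\tfrac18M_\theta^2+\cos\phi-\cos(\phi+4a).\label{I3}
\end{gather}
Expand \eqref{adj}, and eliminate $\psi''$ using \eqref{mathieu}. The coefficient of $\psi'$ vanishes by \eqref{I1}. The coefficient of $K\psi$ is affine in $\bt$. Its constant term vanishes by \eqref{I2}, and its linear term by \eqref{I3}.

For uniqueness we check H\"ormander's condition. The noise fields are $\partial_\phi$ and $\partial_\theta$. Brackets of the drift with $\partial_\theta\pm2\partial_\phi$ separate the two terms of $X$. Further brackets with $\partial_\phi$ give the fields induced on $\Com P^1$ by $i\la S(\vartheta)$ and $i\la^{-1}S(\vartheta)$, for all $\vartheta$. As $\la^2\notin\R$, their real span contains the fields of all complex multiples of $S(\vartheta)$. These span every tangent plane, since the matrices $S(\vartheta)$ have no common eigenvector.

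The semigroup is therefore strong Feller. On a connected space, a strong Feller semigroup that has an invariant probability of full support has no other \cite{BH}.
\end{proof}

Let $\chi=\frac\phi2+a$. In the variables $(\chi,a,\theta)$ we have $|a|\le\al$, the measure $\Pi_\la$ is proportional to $w\,e^{\bt M}d\chi\,da\,d\theta$, and
\begin{equation}\label{MA}
\begin{aligned}
M&=8r\cos a\,\big(p\cos(\theta+\chi)+q\cos(\theta-\chi)\big),\\
A&=\tfrac18M+r\sin a\,\big(p\sin(\theta+\chi)-q\sin(\theta-\chi)\big).
\end{aligned}
\end{equation}
Since $r^2\cos^2a=1-\sin^2a/\sin^2\al$, we can write $M=b\cos(\theta-\theta_0)$ with $\theta_0$ independent of $\theta$. The reflection $(\chi,\theta)\mapsto(-\chi,-\theta)$ preserves $w$ and $M$, and changes the sign of $A-M/8$. Integrating first in $\theta$, we get
\begin{equation}\label{meanA}
\Pi_\la(A/2)=\Pi_\la(M)/16=\ga_{\bt,\mu}(\la).
\end{equation}

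For $\la=i\ka$ we restrict the diffusion to real directions, that is, to the torus $s=0$. There it is elliptic, so it has a unique invariant probability $\Pi_{i\ka}$. As $\al\uparrow\frac\pi2$, the measures $\Pi_\la$ converge weakly to an invariant measure on $s=0$. Hence $\Pi_{i\ka}$ is the image of $C\,w\,e^{\bt M}d\chi\,da\,d\theta$, with $r=1$ and $|a|\le\frac\pi2$, and \eqref{meanA} still holds.

On this torus $\tilde\phi=2\theta$, so $d\tilde\phi=d\omega+2A_\theta\,dx$. By \eqref{MA},
\[
A_\theta=\tfrac18M_\theta+\sin a\,\big(p\cos(\theta+\chi)-q\cos(\theta-\chi)\big).
\]
The integral in $\theta$ of $A_\theta e^{\bt M}$ is therefore $2\pi\cdot4(p^2-q^2)\sin2a\;I_1(\bt b)/b$. Thus
\begin{equation}\label{meanrot}
\Pi_{i\ka}(2A_\theta)=\tilde c(\ka).
\end{equation}
We also let $c=c(\bt,\mu)$ be the mean of the drift $\psi'/(\bt\psi)$ under the stationary law of $\phi_0$.

\subsection{Averaging}
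\begin{lem}\label{lem:avg}
For local Gibbs data and all $y<y'$, the following limits hold in probability:
\begin{enumerate}
\item $d^\ve(Q_y,Q_{y'};\la)\to\int_y^{y'}\ga_{\bt(\sigma),\mu(\sigma)}(\la)\,d\sigma$, for each $\la\in\Hp$ and also in $L^1_\loc(\Hp)$.
\item The increments of $\ve\phi^\ve$ and $\ve\tilde\phi^\ve_\ka$ from $Q_y/\ve$ to $Q_{y'}/\ve$ converge to $\int_y^{y'}c\,d\sigma$ and $\int_y^{y'}\tilde c(\ka)\,d\sigma$, where the parameters are $(\bt,\mu)(\sigma)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\la$, and start $\Phi$ at $y/\ve$ from a fixed real vector. Let $\zeta_x=(\phi,[\Phi])(x)$. Consider the random measure $\Gamma^\ve=d\sigma\otimes\delta_{\zeta_{\sigma/\ve}}$ on the product of $[y,y']$ with the compact state space. Let $\mathcal L_\sigma$ be the generator with parameters $(\bt,\mu)(\sigma)$. For smooth $g(\sigma,\zeta)$, It\^o's formula shows that $\int\mathcal L_\sigma g\,d\Gamma^\ve=O(\sqrt\ve)$ in mean square.

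Every limit in law of $\Gamma^\ve$ therefore has the form $d\sigma\otimes\Gamma_\sigma$, with $\mathcal L_\sigma^*\Gamma_\sigma=0$ for a.e.\ $\sigma$, almost surely. The jumps of $(\bt,\mu)$ do no harm, because the first marginal is Lebesgue measure. By Echeverr\'ia's theorem \cite[Section 4.9]{EtK}, $\Gamma_\sigma$ is invariant, so it equals $\Pi_\la$ with parameters $(\bt,\mu)(\sigma)$. Thus $\Gamma^\ve$ converges in probability.

Test it against $A/2$, for two independent initial vectors, and use \eqref{meanA}. This gives (1) for each $\la$. Convergence in $L^1_\loc$ follows from \eqref{lip} and dominated convergence. For (2), test against the drifts and use \eqref{meanrot}. The martingale terms are $O(\sqrt\ve)$, and changing the initial value of $\tilde\phi$ costs at most $4\pi\ve$.
\end{proof}

\subsection{End of the proof of Theorem \ref{MT2}}
Take $(\bt,\mu)$ constant and write $\ga=\ga_{\bt,\mu}$.

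\medskip
\noindent\textbf{Step 1. Regularity.} The functions $I_0(\bt b)$ and $bI_1(\bt b)$ are entire in $b^2$, and they are positive for $b>0$. So $\ga$ is positive, continuous on $\Hp$, and smooth on each quadrant up to the axis $i\R_+$. By Lemma \ref{lem:avg} it is the Lyapunov exponent, it is subharmonic, and $\ga\le k$.

Therefore $\rho_{\bt,\mu}$ has a smooth density off the axis. Its density on the axis is the jump of the normal derivative divided by $2\pi$, that is, $-\partial_\al\ga/(\pi\ka)$ at $\al=\frac\pi2$. At that angle $\partial_\al b^2=0$, and $b=0$ at $a=\pm\al$. Only the endpoint term in $\partial_\al Z$ survives, and the density on the axis equals
\begin{equation}\label{axis}
\frac{\ga(i\ka)}{\pi\ka\,Z(i\ka)}\int_0^{2\pi}\big(w(\chi,\tfrac\pi2)+w(\chi,-\tfrac\pi2)\big)\,d\chi .
\end{equation}
Since $Z(i\ka)$ grows exponentially in $\ka+\ka^{-1}$, this is integrable, locally uniformly in $(\bt,\mu)$.

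\medskip
\noindent\textbf{Step 2. The potential.} As $\ka\to\infty$ or $\ka\to0$, we have $b/(16k)\to\cos a$ uniformly on the axis. The weight $wI_0(\bt b)/Z$ then concentrates at $a=0$, and $I_1/I_0\to1$ there. So $\ga(i\ka)/k(i\ka)\to1$ at both ends. By (P4), $k-\ga=G\rho_{\bt,\mu}$.

\medskip
\noindent\textbf{Step 3. The charge.} Lemmas \ref{lem:avg} and \ref{lem:var} give $|\tilde c'|\,d\ka\le4\pi\rho_{\bt,\mu}$ on the axis. This is $|\rho^c_{\bt,\mu}|\le\rho_{\bt,\mu}$. We claim that
\begin{equation}\label{cends}
\tilde c(\infty)=-c,\qquad\tilde c(0^+)=c .
\end{equation}
The angle $u=\frac12(\tilde\phi+\phi)$ satisfies
\begin{equation}\label{ueq}
du=\tfrac12(d\phi+d\omega)-p\sin u\,dx-q\sin(u-\phi)\,dx,
\end{equation}
and its mean winding rate is $\frac12(\tilde c+c)$. Let $g$ be smooth, with $g(u+2\pi)=g(u)+2\pi$, and with $g'\ge0$ supported in $\{\sin u\ge\frac12\}$. Then $g(u)$ has the same winding rate. By It\^o's formula, for $\ka\ge1$,
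\[
\tfrac12(\tilde c+c)\le\sup_u\Big[\Big(C-\frac p2\Big)g'+\frac{g''}{4\bt}\Big].
\]
Since $g''=0$ wherever $g'=0$, the right side tends to $0$ as $\ka\to\infty$. Choosing $g'$ supported in $\{\sin u\le-\frac12\}$ gives the opposite inequality. The limit $\ka\to0$ is obtained in the same way from $u-\phi$.

By \eqref{cends},
\begin{equation}\label{cform}
c=2\pi\int d\rho^c_{\bt,\mu},\qquad\tilde c(\ka)=2\pi\int\sgn(|\la|-\ka)\,d\rho^c_{\bt,\mu}.
\end{equation}
So $\rho^c_{\bt,\mu}$ is the density of charge in the sense of \eqref{H2}. \qed

\section{Proof of Theorem \ref{MT1} and of the corollaries}\label{s7}

\subsection{Proof of Theorem \ref{MT1}}
Let $m$ be area on $\Hp$ plus length on $i\R_+$. By Theorem \ref{MT2} and \eqref{axis}, the profile $y\mapsto(\rho_{\bt(y),\mu(y)},\rho^c_{\bt(y),\mu(y)})$ is admissible, with $\ga_0(y)=\ga_{\bt(y),\mu(y)}>0$. By Lemma \ref{lem:avg} and \eqref{cform}, each of the limits \eqref{H1} and \eqref{H2} holds in probability.

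Fix $P$. Every sequence $\ve\to0$ has a subsequence along which these limits hold almost surely, for all rational $\ka$ and for all $y,y'$ that are rational or equal to $x\pm t$. By \eqref{lip}, \eqref{H1} then holds for all $y,y'$. This is all that the proof of Theorem \ref{MT3} uses. So (L1), (L2) and (L3) at $P$ hold almost surely along the subsequence. The limits are deterministic, and convergence in probability follows. \qed

\subsection{Proof of Corollary \ref{MT4}}
Solutions of locally finite energy satisfy
\[
(\partial_t\mp\partial_x)\mathcal E_\pm=\mp2\partial_x(1-\cos\phi).
\]
These laws are invariant under the Euler scaling. Integrate them along light rays and use (L2). This gives the first assertion.

For the second, let $\mathcal M_+=16\int p\,d\rho$. The monotonicity of $N$ in $\xi$ and $\eta$ shows that $\mathcal M_+$ is locally integrable if it is so at $t=0$. By (L2), $16\int pv\,d\rho=2V-\mathcal M_+$. So \eqref{kin} gives $(\partial_t-\partial_x)\mathcal M_+=-2\partial_xV$. Thus $\mathcal M_+$ and $\mathcal E_+$ solve the same transport equation with the same data. The other sign is analogous. \qed

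\subsection{Proof of Corollary \ref{MT5}}
As in Theorem \ref{MT1}, it suffices to prove \eqref{H1} and \eqref{H2} in probability. In the gauge $e^{\phi J/4}\Phi$, equation \eqref{laxx} depends on $\phi$ only modulo $2\pi$. The transfer matrices $\mathsf C(\la)$ of the cells are therefore independent random matrices. That of the vacuum is diagonal, with entries of modulus $e^{\pm kL}$.

\medskip
\noindent\textbf{Step 1. Extreme values of $\ka$.} The function $\phi_x+\phi_t$ is bounded in $L^2$ on unit intervals. By \eqref{ueq} and Duhamel's formula, if $u=0$ at some point and $\ka$ is large, then $|u|\le C\ka^{-1/2}$ to the right of that point. So $u$ does not wind, and $\partial_x\log|\Phi|\ge k-O(1)$. For small $\ka$ the same holds with $u-\phi$ in place of $u$. In particular $\log|\mathsf C_{11}(i\ka)|=kL-O(1)$ at both ends, for every cell.

\medskip
\noindent\textbf{Step 2. Irreducibility.} Suppose that the matrix of some cell is diagonal for all $\la$. Then $kL-\log|\mathsf C_{11}|$ is harmonic and lies in $[0,2kL]$, so it vanishes by (P4) and Step 1. By \eqref{growth}, $f_1=f_2=1$ throughout the cell. This forces $\phi=0$ and $\phi_t=0$, so the cell is the vacuum.

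Using $\mathsf C(\bar\la)^*=\mathsf C(\la)^{-1}$, we deduce that any other cell has four nonzero entries for $\la$ outside a discrete set. A finite set of lines preserved by the vacuum matrix consists of coordinate axes. Hence, for such $\la$, the cell matrices generate an unbounded group that preserves no finite set of lines.

\medskip
\noindent\textbf{Step 3. The profile.} For independent identically distributed matrices with this property, Furstenberg's theorems state that the Lyapunov exponent is positive, and that the growth rate of a unit vector converges to it in mean, uniformly in the vector \cite[Chapter 4]{BQ}. Let $\ga_j$ be the exponent per unit length on the $j$-th interval. Applying the theorem successively on each interval gives \eqref{H1}, with $\ga_0(y)=\ga_j$ on that interval.

Each $\ga_j$ is subharmonic, as a decreasing limit of subharmonic functions. By Step 1 and (P4), $\ga_j=k-G\rho_j$. The measure $\rho_j$ has no atoms, so $\ga_j>0$ $\rho_j$-a.e. We take $m=\sum_j\rho_j$.

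Finally, the increments of $\tilde\phi_\ka$ are additive up to an error $4\pi$. By the subadditive ergodic theorem they have a mean rate $\tilde c_j(\ka)$, and $\phi_0$ has a mean slope $c_j$. Lemma \ref{lem:var} gives $|d\tilde c_j|\le4\pi\rho_j$ on the axis. Step 1 gives $\tilde c_j=-c_j$ for large $\ka$, and $\tilde c_j=c_j$ for small $\ka$. So \eqref{H2} holds with $\rho^c_j=-\frac1{4\pi}d\tilde c_j$, and the profile is admissible. \qed

\appendix
\section{Proof of \eqref{I1}--\eqref{I3}}\label{app}

From the definitions, $A_\phi=\frac12B_\theta$ and $B_{\theta\phi}=-\frac12A$. Therefore
\[
M_\phi=\frac{4\tau(\tau B_\theta-sA)}{\tau^2+s^2}=\frac{4\tau\,Xs}{\tau^2+s^2}=4Xa,
\]
which is \eqref{I1}. Next, $M_{\phi\phi}=-M/4$ and $M_{\theta\theta}=-M$, so the left side of \eqref{I2} is $-M/4$. Its right side is
\[
-2A+\frac{2s^2A-2\tau sB_\theta}{\tau^2+s^2}=-\frac M4 .
\]

For \eqref{I3}, put
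\[
\zeta_1=re^{i(\theta+\phi/2)},\quad\zeta_2=re^{i(\theta-\phi/2)},\qquad z_1=\frac{\tau\zeta_1}{\tau-is},\quad z_2=\frac{\tau\zeta_2}{\tau+is}.
\]
Then $M=8\re(pz_1+qz_2)$, and
\[
\tfrac12M_\phi^2+\tfrac18M_\theta^2=16\big(p^2(\ima z_1)^2+q^2(\ima z_2)^2\big).
\]
Write \eqref{X} as $X=pX_1+qX_2$. The substitution $(\phi,\tau)\mapsto(-\phi,-\tau)$ exchanges the indices $1$ and $2$. From \eqref{X},
\[
X_1s=-s\re\zeta_1-\tau\ima\zeta_1,\qquad X_1\zeta_1=1+i\tau s-\zeta_1\re\zeta_1 .
\]
Using these formulas, their counterparts for $X_2$, and $\zeta_1=e^{i\phi}\zeta_2$, we find
\[
X_1z_1=\frac{\tau(1+i\tau s)}{\tau-is}-z_1^2,\qquad
X_2z_1=-ie^{i\phi}\,\frac{\tau s(1+\tau^2)}{(\tau-is)^2}=-\frac i2(1+\tau^2)\sin2a\;e^{i(\phi+2a)} .
\]
The real part of the first fraction is $|z_1|^2$. Hence $\re X_1z_1=2(\ima z_1)^2$, and by symmetry $\re X_2z_2=2(\ima z_2)^2$. These two terms contribute $\frac12M_\phi^2+\frac18M_\theta^2$ to $XM$.

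By symmetry again, $\re X_1z_2=\re X_2z_1$. Since $4pq(1+\tau^2)=1$, the two cross terms contribute
\[
16pq\,\re X_2z_1=2\sin2a\,\sin(\phi+2a)=\cos\phi-\cos(\phi+4a).
\]
This proves \eqref{I3}.

\end{document}
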